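# Counting holomorphic maps onto a general Riemann surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a subexponential bound in the effective de Franchis problem. If $Y$ is a very general compact Riemann surface of genus $h\ge 3$, then every compact Riemann surface of genus $g\ge h$ admits at most $\exp(C(g/h)^{5/6}\log(2g/h))$ nonconstant holomorphic maps to $Y$, where $C$ is an absolute constant. The main idea is that when $Y$ moves along a complete curve in moduli space, the maps become solutions of a highly overdetermined system of quadratic equations, which Hodge theory controls well enough for an entropy argument to apply.

## 1. Introduction

For compact Riemann surfaces $X$ and $Y$ of genera $g\ge h\ge 2$, write $\operatorname{Hol}(X,Y)$ for the set of nonconstant holomorphic maps $X\to Y$. De Franchis proved in 1913 that this set is finite. The *effective de Franchis problem* asks how large it can be.

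Chen and Salter [CS] reduced the classification of holomorphic maps between the ordered configuration spaces $\operatorname{PConf}_n(X)$ and $\operatorname{PConf}_m(Y)$ to the study of $\operatorname{Hol}(X,Y)$. They also pointed out the gap in our knowledge of this set: known examples grow linearly in $g$, while known upper bounds grow at least exponentially. Heier [He, Conjecture 2.2] conjectured a polynomial bound. To our knowledge, there was no $Y$ for which even a bound $e^{o(g)}$, valid for all $X$, had been established.

We obtain such a bound for almost all $Y$. Our results are as follows, with $C$ an absolute constant.

- **Theorem 6.1:** *If $Y$ is very general of genus $h\ge3$, then for every $X$ of genus $g\ge h$,*
$$|\operatorname{Hol}(X,Y)|\le \exp\big(C(g/h)^{5/6}\log(2g/h)\big).$$
- **Theorem 5.1:** *The same bound holds for the number of surjective fiberwise maps from a genus $g$ fibered surface to a Kodaira fibration of fiber genus $h$ with Zariski dense monodromy.*
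- **Corollary 6.2:** *For such $Y$ and fixed $n,m$, the number of nonconstant holomorphic maps $\operatorname{PConf}_n(X)\to\operatorname{PConf}_m(Y)$ is subexponential in $g$.*

Here "very general" means outside a countable union of proper subvarieties of $\mathcal M_h$. Nothing is assumed about $X$ or about the degrees of the maps.

**What remains open.** These results fall short of Heier's conjecture. The bound is not polynomial, and the proof needs $Y$ to move in a complete family of smooth curves. This excludes $h=2$, and it gives no bound for all $X$ when $Y$ is a given curve over $\overline{\mathbb Q}$.

**Question 1.1.** Is $|\operatorname{Hol}(X,Y)|\le e^{o(g)}$ for every fixed $Y$ of genus at least two?

**Prior results.** Tanabe [T1] proved a bound of the form $(cg)^{2g}$. Further bounds are due to Naranjo–Pirola [NP], Chamizo–Fuertes [CF] and Chamizo [Ch]. When the target is allowed to vary, Kani [Ka] showed that no polynomial bound is possible; see [T2] for a recent upper bound.

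The usual approach regards a map as a vector in $\operatorname{Hom}(\operatorname{Jac}X,\operatorname{Jac}Y)\otimes\mathbb R$ and shows that distinct maps are well separated, as in Mumford's gap principle [Mu]. Separation alone cannot give less than an exponential in the rank of this group, and that rank is only known to be at most linear in $g$. The uniform Mordell–Lang theorem [DGH, Kü] is likewise exponential in the rank.

**Proof strategy.** We place $Y$ in a complete family $\mathcal Y\to T$, so that $X$ sweeps out a surface $S$. Each map gives a vector $f\in H^1(S,H)$, where $H$ is the local system of first homology groups of the fibers of $\mathcal Y$. Modulo classes from $T$, these vectors span a space of dimension at most $r\approx g/h$. They all satisfy one vector-valued quadratic equation $B(f,f)=Lf$.

The Hodge index theorem and the Hodge–Riemann relations show that this equation behaves like roughly $r^2$ independent scalar equations. A set of more than $\exp(Cr^{5/6})$ vectors, on the other hand, carries a probability measure with very small third moments. These two facts are incompatible (Section 4). That argument treats one scale of intersection numbers at a time, and a dimension count then combines the scales (Section 5).

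Several ingredients come from earlier work. The description of the cohomology of a surface bundle used in Section 3 is due to Kawazumi–Morita [KM]. The quadratic equation is a form of the two-step nilpotent obstruction to sections, as in Hain [Ha]. Our use of the Hodge–Riemann relations parallels Zhang's work on Gross–Schoen cycles [Zh]. The idea of spending a sublinear amount of entropy to control the moments of a measure comes from Barak–Kothari–Steurer [BKS] and Eldan [E].

Throughout, the constants implied by $\lesssim$ and $O(\cdot)$ are absolute.

## 2. Background

### 2.1. Some results from Hodge theory

Let $S$ be a smooth projective surface and put $N=H^{1,1}(S,\mathbb R)$. By the Hodge index theorem, the intersection form on $N$ is Lorentzian. Let $\mathcal C\subset N$ be the closed positive cone, which contains all nef classes. Fix a nonzero $F\in\mathcal C$ with $F^2=0$. The form is negative semidefinite on $F^\perp$, and $x^2y^2\le(x\cdot y)^2$ for $x\in N$ and $y\in\mathcal C$.

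**Lemma 2.1.** *For $x,y,z\in\mathcal C$:*

1. $x\cdot y\ge\sqrt{x^2y^2}$;
2. $(x\cdot z)\,y^2\le2(x\cdot y)(y\cdot z)$;
3. $(x\cdot z)(y\cdot F)\le2(x\cdot y)(z\cdot F)+2(y\cdot z)(x\cdot F)$.

*Proof.* Part (1) is the reverse Cauchy–Schwarz inequality. For (2), we may assume $y=(1,0,\dots,0)$ in standard coordinates, and then $x\cdot z\le 2x_0z_0$.

Both sides of (3) are trilinear, so we may assume that $x,y,z$ are null. The claim is clear if one of them is proportional to $F$. Otherwise scale each to have product $1$ with $F$. Then $2x\cdot y=-(x-y)^2$, and (3) follows from the triangle inequality in $F^\perp$. ∎

We also need the Hodge–Riemann relations with coefficients, due to Deligne (see [Zu, §2]).

**Theorem 2.2.** *Let $\mathbb W$ be a polarized real variation of Hodge structure of weight $-2$ on $S$, with $H^4(S,\mathbb W)=0$. Then $H^2(S,\mathbb W)$ has a Hodge structure of weight zero, in which closed forms of total type $(i,j)$ represent classes of type $(i,j)$. The pairing given by cup product and the polarization is definite on real classes of type $(0,0)$.*

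The vanishing of $H^4$ ensures that every class is primitive.

### 2.2. Entropy and finite sets of vectors

For a probability measure $\nu$ on a finite set $E$, let $\operatorname{Ent}(\nu)$ be its Shannon entropy. Conditioning on a nonempty subset $E'\subset E$ and its complement gives
$$\nu(E')\log\frac{|E|}{|E'|}\le\log|E|-\operatorname{Ent}(\nu)+\log2.\tag{2.1}$$

**Lemma 2.3.** *Let $1\le A\le r$. Given a finite family of unit vectors $v$ in a Euclidean space of dimension at most $r$, there is a vector $e$ with $|e|\le1$ such that $\langle e,v\rangle\ge\sqrt{A/6r}$ for a proportion at least $e^{-4A}$ of the family.*

*Proof.* Let $z$ be a standard Gaussian vector, and for fixed $v$ write $z=tv+z'$ with $z'\perp v$. With probability at least $\frac12(2\pi)^{-1/2}e^{-2A}\ge e^{-4A}$, we have $\sqrt A\le t\le\sqrt A+1$ and $|z'|^2\le2r$. In that event $|z|^2\le6r$. Average over the family and take $e=z/|z|$ for a suitable $z$. ∎

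**Lemma 2.4 (Stable measures).** *Let $E$ be a finite nonempty subset of a Euclidean space with $|f|^2\le2$ for all $f\in E$, and let $A\ge1$. There is a probability measure $\nu$ on $E$ with the following properties. Put $m=\mathbb E_\nu f$, $x=f-m$ and $\Sigma=\mathbb E_\nu\,x\otimes x$. Then*
$$\operatorname{Ent}(\nu)\ge\log|E|-4A,\qquad \Sigma\le A^{-1}I,\qquad \|\mathbb E_\nu\,\varphi\,x\otimes x\|_{HS}\le\frac2A\|\varphi\|_{L^2(\nu)}$$
*for every function $\varphi$ of mean zero.*

*Proof.* Choose $\nu$ maximizing
$$\Psi(\nu)=\operatorname{Ent}(\nu)-A\operatorname{tr}\Sigma+\operatorname{tr}\big((I+A\Sigma)^{-1}-I\big).$$
The last two terms have sum in $[-4A,0]$. Comparison with the uniform measure gives the entropy bound.

For $\varphi$ of mean zero, put $w=\mathbb E\,\varphi x$ and $M=\mathbb E\,\varphi\,x\otimes x$, and let $G=(I+A\Sigma)^{-1}$. For small $t$, the measure $(1+t\varphi)\nu$ has covariance $\Sigma+tM-t^2w\otimes w$. The coefficient of $t^2$ in $\Psi((1+t\varphi)\nu)$ is nonpositive, so
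$$A|w|^2+A|Gw|^2+A^2\operatorname{tr}(GMGMG)\le\tfrac12\mathbb E\,\varphi^2.$$
Each term on the left is nonnegative.

Take $\varphi=\langle e,x\rangle$, where $e$ is a unit eigenvector of $\Sigma$ with eigenvalue $\lambda$. This gives $A\lambda^2\le\lambda/2$. Hence $\Sigma\le(2A)^{-1}I$ and $G\ge\frac23I$. For general $\varphi$ we now get $\frac8{27}A^2\|M\|_{HS}^2\le\frac12\mathbb E\,\varphi^2$. ∎

## 3. The quadratic equation satisfied by a holomorphic map

In Sections 3–5 we fix the following data.

- A smooth projective family $\pi:\mathcal Y\to T$ of curves of genus $h\ge3$ over a smooth projective curve, with monodromy Zariski dense in $\operatorname{Sp}_{2h}$.
- A smooth projective surface $S$ and a surjective morphism $q:S\to T$ with connected fibers, whose general fiber has genus $g\ge h$.
- An integer $d\ge1$ for which the set $\operatorname{Hol}_d$ of $T$-morphisms $S\to\mathcal Y$ of degree $d$ is nonempty.

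The set $\operatorname{Hol}_d$ is finite by the theorem of de Franchis. Let $F\in N$ be the class of a fiber of $q$, divided by $2hd$.

The *projective norm* of a multilinear form on a Euclidean space is the infimum of $\sum\prod|\ell_i|$ over its expressions as a sum of products of linear forms $\ell_i$. The next proposition contains all the geometry that we use.

**Proposition 3.1.** *There are a finite-dimensional real vector space $V\supset\operatorname{Hol}_d$, a Euclidean space $W$, a linear map $L:V\to W$, and symmetric bilinear maps $p:V\times V\to N$ and $B:V\times V\to W$ with the following properties. Write $p(v)=p(v,v)$ and $\langle a,b\rangle_F=p(a,b)\cdot F$.*

**(P1)** *For $v\ne0$, the class $p(v)$ is nef and nonzero. The null space $V_0$ of $|\cdot|_F$ has codimension at most $g/h$.*

**(P2)** *For $f\in\operatorname{Hol}_d$, we have $|f|_F=1$ and $p(f)^2=\delta_0$, where $\delta_0>0$ is independent of $f$. For distinct $f,f'\in\operatorname{Hol}_d$ and nef $y$,*
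$$p(f,f')\cdot y\le\tfrac1{2h}\big(p(f)+p(f')\big)\cdot y.$$

**(P3)** *For $a,b,a',b'\in V$,*
$$\langle B(a,b),B(a',b')\rangle=\tfrac12p(a,a')\cdot p(b,b')+\tfrac12p(a,b')\cdot p(b,a')+\tfrac1{2h}p(a,b)\cdot p(a',b').$$

**(P4)** *$B(f,f)=Lf$ for all $f\in\operatorname{Hol}_d$, and $L(V_0)=0$.*

**(P5)** *For $\beta,\beta'\in V_0$, $a,a'\in V$ and $f\in\operatorname{Hol}_d$,*
$$p(\beta,\beta')\in\mathbb RF,\qquad p(a,\beta)\cdot p(a',\beta')=-\tfrac1{2h}p(a,a')\cdot p(\beta,\beta'),\qquad p(f)\cdot p(f,\beta)=0.$$

**(P6)** *Let $V_1\subset V$ be a subspace with an inner product and an orthonormal basis $(e_i)$. The four-linear form $p(a,b)\cdot p(a',b')$ on $V_1$ has projective norm at most $3\big(\sum_ip(e_i)\big)^2$.*

### 3.1. Cohomology of the family

Let $H$ be the local system with fibers $H_1(Y_t,\mathbb R)$. Each fiber is the Lie algebra of $\operatorname{Jac}Y_t$, and so is a Hermitian space whose Kähler form is the intersection pairing. Let $\theta\in\Lambda^2H$ be the invariant tensor dual to this pairing, and write $\Lambda^2H=\mathbb R\theta\oplus\Lambda^2_0H$. By Zariski density, $H$ is absolutely irreducible and $\theta$ spans the invariants of $H\otimes H$. Poincaré duality then gives
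$$H^0(T,\Lambda_0^2H)=H^2(T,\Lambda_0^2H)=0,\qquad H^2(T,H\otimes H)=H^2(T,\mathbb R)\,\theta.\tag{3.1}$$

Consider the holomorphic map $y\mapsto(2h-2)y-K_{Y_t}$ from $\mathcal Y$ to the relative Jacobian $H/H_{\mathbb Z}$. Differentiate it in flat coordinates and divide by $2h-2$. The result is a closed $H$-valued $1$-form $\alpha$ on $\mathcal Y$. It is complex linear at every point, because flat local sections of $H/H_{\mathbb Z}$ are holomorphic. Its restriction to a fiber represents the identity map of $H_t$.

For $H$-valued $1$-forms $a,b$, let $p(a,b)$ be the contraction of $a\wedge b$ with the intersection pairing. This is symmetric in $a$ and $b$. If $a$ is complex linear, then $p(a,a)$ is twice the pullback of the Kähler form, so it is a semipositive $(1,1)$-form.

Let $\omega$ be the relative canonical class of $\pi$ and $\Phi$ the class of a fiber. We have $\omega^2>0$ by Arakelov [A]. Put
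$$\xi=\frac{\omega-\varepsilon\Phi}{2h-2},\qquad\varepsilon=\frac{\omega^2}{4h-4}.$$
Then $\pi_*\xi=1$ and $\xi^2=0$. Also $\pi_*(\xi\alpha)=0$. Indeed, for a divisor $D$ on $\mathcal Y$, the class $(2h-2)\pi_*([D]\alpha)$ is the flat derivative of the section $(2h-2)D|_{Y_t}-(\deg D|_{Y_t})K_{Y_t}$ of the Jacobian. This section vanishes when $D$ is a relative canonical divisor or a fiber.

By Leray–Hirsch, for a local system $\mathbb U$ on $T$, each class in $H^2(\mathcal Y,\mathbb U)$ is uniquely of the form
$$u_2+u_1\alpha+u_0\xi,\qquad u_2\in H^2(T,\mathbb U),\quad u_1\in H^1(T,\operatorname{Hom}(H,\mathbb U)),\quad u_0\in H^0(T,\mathbb U).$$
Up to sign, the coefficients are recovered by multiplying by $\xi$, $\alpha$ and $1$ and integrating over the fiber. The same is true after base change.

We apply this twice. First, the diagonal in $\mathcal Y\times_T\mathcal Y$ has class
$$[\Delta]=\xi_1+\xi_2-p(\alpha_1,\alpha_2),\tag{3.2}$$
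where the sign can be checked on a fiber. Restricting to $\Delta$ and using adjunction gives
$$p(\alpha,\alpha)=2h\xi+\varepsilon\Phi.\tag{3.3}$$
Second, by (3.1), the $\Lambda_0^2H$-component of $\alpha\wedge\alpha$ satisfies
$$(\alpha\wedge\alpha)_0=\chi\,\alpha\qquad\text{for some }\chi\in H^1(T,\operatorname{Hom}(H,\Lambda_0^2H)).\tag{3.4}$$

### 3.2. Proof of Proposition 3.1

Let $V$ be the real span of the forms $f^*\alpha$ for $f\in\operatorname{Hol}_d$. We write $f$ for $f^*\alpha$; by (P2) with $y=F$, distinct maps will give distinct vectors. Let $p$ be as above. Let $B(a,b)\in H^2(S,\Lambda_0^2H)$ be the class of $(a\wedge b)_0$, and let $W$ be the span of these classes.

**(P1).** The first assertion follows from semipositivity. Moreover, $|v|_F=0$ exactly when the class of $v$ restricts to zero on a general fiber $X$. Thus $V/V_0$ embeds in the space of monodromy-equivariant maps $H_1(X,\mathbb R)\to H_t$. This space has dimension at most $2g/2h$, since $H$ is absolutely irreducible.

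**(P2).** By (3.3), we have $p(f)\cdot F=1$ and $p(f)^2=4hd\varepsilon$. For $f\ne f'$, equations (3.2) and (3.3) give
$$\tfrac1{2h}\big(p(f)+p(f')\big)-p(f,f')=(f,f')^*[\Delta]+2d\varepsilon F,$$
and the right side is effective.

**(P3).** Pair $H\otimes H$ with itself by $(x\otimes y,x'\otimes y')=(x\cdot x')(y\cdot y')$. Since classes of degree one anticommute,
$$(a\wedge b,a'\wedge b')=-p(a,a')\cdot p(b,b').$$
The $\Lambda^2H$-component of $a\wedge b$ is $\frac12(a\wedge b+b\wedge a)$. Its $\theta$-component is $p(a,b)\theta/2h$, and $(\theta,\theta)=2h$. Hence the right side of (P3) equals $-(B(a,b),B(a',b'))$. We take this as the definition of $\langle\cdot,\cdot\rangle$ on $W$.

Complex linearity says that elements of $V$ have total Hodge type $(0,0)$, so the same holds for $W$. Also $H^4(S,\Lambda_0^2H)=0$ by duality, since $\pi_1(S)\to\pi_1(T)$ is surjective. By Theorem 2.2, the form on $W$ is definite. It is positive because $\langle B(f,f),B(f,f)\rangle=(1+\frac1{2h})\delta_0>0$.

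**(P4) and (P5).** The quotient of $\pi_1(S)$ by the image of $\pi_1(X)$ is the orbifold fundamental group of the base [Xi]. Its cone generators have finite order and act trivially on $H$, so every cocycle vanishes on them. Consequently the class of each $\beta\in V_0$ is pulled back from $H^1(T,H)$.

Set $Lv=(q^*\chi)v$. Pulling back (3.4) gives $B(f,f)=Lf$, and in particular $L(V)\subset W$. By (3.1), $L(V_0)=0$.

Also by (3.1), we have $\beta\wedge\beta'=p(\beta,\beta')\theta/2h$ with $p(\beta,\beta')\in\mathbb RF$. Therefore
$$p(a,\beta)\cdot p(a',\beta')=-(a\wedge a',\beta\wedge\beta')=-\tfrac1{2h}p(a,a')\cdot p(\beta,\beta').$$
Finally, $p(f)\cdot p(f,\beta)$ is $d$ times the corresponding integral over $\mathcal Y$. That integral vanishes because $\pi_*(p(\alpha,\alpha)\alpha)=0$ by (3.3).

**(P6).** Consider the form $P=\sum p(e_i)$ at a point of $S$. If $P\wedge P=0$ there, then all elements of $V_1$ vanish on a common complex line, and $p(a,b)\wedge p(a',b')=0$.

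Otherwise choose a $P$-unitary basis $\partial_1,\partial_2$ of the tangent space. With a suitable scaling of the Hermitian metric on $H$, the matrix of $p(a,b)$ is
$$M_{ij}=\tfrac12\big(\langle a\partial_i,b\partial_j\rangle+\langle b\partial_i,a\partial_j\rangle\big),$$
and each map $a\mapsto a\partial_i$ on $V_1$ has Hilbert–Schmidt norm $1$. So the real and imaginary parts of $M_{ij}$ are bilinear forms of projective norm at most $1$. Now
$$p(a,b)\wedge p(a',b')=\tfrac12\big(M_{11}M'_{22}+M_{22}M'_{11}-2\operatorname{Re}(M_{12}\overline{M'_{12}})\big)\,P\wedge P.$$
The coefficient of $P\wedge P$ has projective norm at most $3$. Integrating over $S$ proves the claim. ∎

We record a consequence of (P3) and (P5). Put $\gamma=\frac12-\frac{h+1}{4h^2}$, so that $\frac7{18}\le\gamma\le\frac12$. Then
$$\langle B(a,\beta),B(a',\beta')\rangle=\gamma\,p(a,a')\cdot p(\beta,\beta')\qquad(\beta,\beta'\in V_0).\tag{3.5}$$
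In particular, $B$ vanishes on $V_0\times V_0$.

## 4. Counting at a single scale

For $f,f'\in\operatorname{Hol}_d$, define
$$\delta(f,f')=p(f)\cdot p(f'),\qquad D(f,s)=\{f'\in\operatorname{Hol}_d:\delta(f,f')\le s\}.$$
By Lemma 2.1, we have $\delta\ge\delta_0$ and $\delta(f,f'')\le2\delta(f,f')+2\delta(f',f'')$. We think of $\delta$ as a squared distance, and we call $D(f,s)$ a ball.

**Proposition 4.1.** *For every $0<\eta<1$ there are $c$ and $r_0$, depending only on $\eta$, with the following property. If $r\ge\max(g/h,r_0)$ is an integer and $E\subset D(f_0,s)$ is nonempty, then*
$$|E|\le\exp(cr^{5/6})\cdot\max\Big(1,\ \max_{f\in E}|E\cap D(f,\eta s)|\Big).$$

We first normalize. Replacing $\operatorname{Hol}_d$, $F$, $L$ by $\lambda\operatorname{Hol}_d$, $\lambda^{-2}F$, $\lambda L$ preserves (P1)–(P6) and multiplies $\delta$ by $\lambda^4$. So we may assume $s=1$.

Put $\Omega=F+p(f_0)$, so that $\Omega^2\ge2$. Give $V$ the inner product $\langle a,b\rangle=p(a,b)\cdot\Omega$. Then
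$$|v|_F\le|v|,\qquad |f|^2\le2\quad(f\in E),\qquad p(\beta,\beta')=\langle\beta,\beta'\rangle F\quad(\beta,\beta'\in V_0).$$
Writing $4p(a,b)=p(a+b)-p(a-b)$ for unit vectors and applying Lemma 2.1(2) with $y=\Omega$, we obtain
$$|p(a,b)\cdot p(a',b')|\le|a||b||a'||b'|.\tag{4.1}$$
Let $V_1=V_0^\perp$, which has dimension at most $r$, and fix an orthonormal basis $(e_i)$ of $V_1$. We write $v=v^1+v^0$ for the decomposition $V=V_1\oplus V_0$.

Set $A=c_1r^{5/6}$ and $c=2700c_1$. The constant $c_1$ will be large in terms of $\eta$, and $r_0$ will be large in terms of both. In particular, $\max(\sqrt r,360/\eta)\le A\le r$. **For the rest of this section, suppose that $E$ violates the proposition.**

### 4.1. An upper bound for $B$

We regard $B$ as a linear map $V\otimes V\to W$.

**Lemma 4.2.** *If $\Pi$ is an orthogonal projection of $W$ of rank at most $r$, then $\|\Pi B\|_{HS}^2\lesssim r^{3/2}$.*

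*Proof.* By (3.5), $B$ has operator norm at most $1$ on each of $V_1\otimes V_0$, $V_0\otimes V_1$ and $V_0\otimes V_0$. These blocks contribute $O(r)$.

Let $Q$ be the four-linear form $p(a,b)\cdot p(a',b')$ on $V_1$. By the Hodge index theorem, $(\sum p(e_i))^2\le r^2/2$. So $Q$ has projective norm $O(r^2)$ by (P6). Pairing $Q$ with itself and using (4.1) gives $\|Q\|_{HS}^2\lesssim r^2$.

By (P3), the restriction $B_1$ of $B$ to $V_1\otimes V_1$ therefore satisfies $\|B_1^*B_1\|_{HS}\lesssim r$. Hence
$$\|\Pi B_1\|_{HS}^2=\operatorname{tr}(\Pi B_1B_1^*)\le\sqrt r\,\|B_1^*B_1\|_{HS}\lesssim r^{3/2}.\qquad∎$$

### 4.2. A lower bound for $B$

Let $\nu$ be a probability measure on $E$ with mean $m$. Put $x=f-m$, and let $\Sigma$ be the covariance. Consider the functions $\ell(x)$, where $\ell$ is a linear form on $V$ vanishing on $V_0$. Choose an $L^2(\nu)$-orthonormal basis $(\varphi_j)$ of this space; it has at most $r$ elements. Put
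$$w_j=\mathbb E\,\varphi_jx,\qquad P=\sum_jp(w_j).$$
Then $x=\sum\varphi_jw_j+x_0$, where $x_0$ takes values in $V_0$ and is uncorrelated with every $\varphi_j$. It follows that
$$\sum_jw_j\otimes w_j\le\Sigma,\qquad P\cdot\Omega=\sum_j|w_j|^2\le2.$$

**Lemma 4.3.** *Suppose that $\operatorname{Ent}(\nu)\ge\log|E|-26A$ and $\Sigma\le A^{-1}I$. Then $|m|_F^2\le0.35$ and $P^2\ge\eta/12$. Moreover, for every $u\in V$,*
$$-\sum_jp(u,w_j)^2\le0.65\,p(u)\cdot P.$$

*Proof.* By (2.1) and the assumption on $E$, each point and each set $E\cap D(f,\eta)$ with $f\in E$ has measure at most $0.01$. Thus $\bar p=\mathbb E\,p(f)$ satisfies $\bar p^2\ge0.99\eta$.

Averaging (P2), we find that for nef $y$,
$$p(m)\cdot y\le(\tfrac1h+0.01)\,\bar p\cdot y\le0.35\,\bar p\cdot y.$$
Taking $y=F$ gives the first claim. The class $\widetilde P=\mathbb E\,p(x)=\bar p-p(m)$ is nef. Taking $y=\widetilde P$ and then $y=\bar p$ gives $\widetilde P^2\ge0.65^2\,\bar p^2$.

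Next, $\widetilde P=P+tF$ with $t=\mathbb E|x_0|^2$. To bound $t$, let $\rho:V\to V_0$ be the orthogonal projection for the inner product $p(\cdot,\cdot)\cdot\bar p$. For $\beta=\rho f$, property (P5) gives
$$|\beta|^2=p(f,\beta)\cdot\bar p=p(f,\beta)\cdot(\bar p-p(f)),\qquad -p(f,\beta)^2=|\beta|^2/2h.$$
Both $p(f,\beta)$ and $\bar p-p(f)$ lie in $F^\perp$. Cauchy–Schwarz gives $|\beta|^2\le-(\bar p-p(f))^2/2h$, and averaging gives $\mathbb E|\rho f|^2\le\bar p^2/6$.

The vector $x-\rho x$ depends only on $x$ modulo $V_0$. So $x_0$ is obtained from $\rho x$ by removing its components along the $\varphi_j$, and $t\le\mathbb E|\rho x|^2\le\bar p^2/6$. Since $\widetilde P\cdot F\le1$,
$$P^2\ge\widetilde P^2-2t\ge(0.65^2-\tfrac13)\,\bar p^2\ge\eta/12.$$

For the last claim, put $b=\sum_jB(w_j,w_j)$. The Hodge index theorem gives $p(w_i,w_j)^2\le\frac12\langle w_i,w_j\rangle^2$. Hence, by (P3),
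$$|b|^2=\sum_{i,j}p(w_i,w_j)^2+\frac{P^2}{2h}\le\frac1A+\frac{P^2}6\le\frac{P^2}5.$$
Also $|B(u,u)|^2\le\frac76p(u)^2$. Using (P3), Cauchy–Schwarz in $W$, and Lemma 2.1(1), we conclude that
$$-\sum_jp(u,w_j)^2=\frac{p(u)\cdot P}{2h}-\langle B(u,u),b\rangle\le\Big(\frac16+\sqrt{\frac7{30}}\Big)\,p(u)\cdot P\le0.65\,p(u)\cdot P.\qquad∎$$

### 4.3. Removing the linear term

Fix $m_0\in V$, and let $\Pi$ be the orthogonal projection of $W$ onto the image of the linear map $2B(m_0,\cdot)-L$. Put $\Pi^\perp=I-\Pi$. By (P4),
$$\Pi^\perp B(f-m_0,f-m_0)\ \text{ is independent of }f\in\operatorname{Hol}_d.\tag{4.2}$$
The next lemma bounds what is lost by projecting.

**Lemma 4.4.** *Suppose that $|m_0|^2\le2$ and $|m_0|_F^2\ge A/6r$. There is a positive semidefinite quadratic form $J$ on $V$, with $\operatorname{tr}J\lesssim r^{3/2}/A$, such that the following holds. For every $u\in V$, and all vectors $w_j$ with $\sum w_j\otimes w_j\le A^{-1}I$ and $\sum|w_j|^2\le2$,*
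$$\sum_j|\Pi B(u,w_j)|^2\le-\frac1{42}\sum_jp(u,w_j)^2+O\Big(J(u)+\big(rA^{-2}+A^{-1/2}\big)|u|^2\Big).$$

*Proof.* Let $n=m_0^1/|m_0|_F\in V_1$. Then $|n|_F=1$ and $|n|^2\lesssim r/A$. The map $2B(m_0,\cdot)-L$ sends $V_0$ onto $B(n,V_0)$. So $\Pi=\Pi'+\Pi''$, where $\Pi''$ projects onto $B(n,V_0)$ and $\Pi'$ is an orthogonal projection of rank at most $r$.

For $y\in N$, define $Z_y:V_1\to V_0$ by $\langle Z_ya,\beta\rangle=y\cdot p(a,\beta)$. The classes $p(a,\beta)$ occurring here are orthogonal to $F$ and $\Omega$, and hence to $p(f_0)$. We may therefore replace $y$ by $y-(y\cdot F)p(f_0)\in F^\perp$. Bessel's inequality in $F^\perp$ and (P5) give
$$\|Z_y\|_{HS}^2\le\frac1{2h}\big(-y^2+2(y\cdot F)(y\cdot p(f_0))\big).\tag{4.3}$$
This holds for the norm $|\cdot|_F$ on $V_1$, and so also for the larger norm $|\cdot|$.

Write $Z(a)=Z_{p(a,n)}$. By (4.1) and (4.3), $\|Z(a)\|_{HS}^2\lesssim|a|^2r/A$. Define
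$$J(u)=\langle u,n\rangle_F^2+\frac1A\sum_i|Z(e_i)u^1|^2+\frac1A\|\Pi'B(u,\cdot)\|_{HS}^2.$$
By Lemma 4.2, $\operatorname{tr}J\lesssim1+r^2/A^2+r^{3/2}/A\lesssim r^{3/2}/A$. The hypothesis on the $w_j$ gives $\sum_j|\Pi'B(u,w_j)|^2\le J(u)$.

It remains to treat $\Pi''$. By (P3) and (P5), for $w\in V$ and $\beta\in V_0$,
$$\langle B(u,w),B(n,\beta)\rangle=\Big\langle \zeta(w)+\frac1{2h}Z_{p(u,w)}n,\ \beta\Big\rangle,$$
where
$$2\zeta(w)=Z(u)w^1+Z(w^1)u^1+\big(1-\tfrac1{2h}\big)\langle u,n\rangle_F\,w^0+\langle w,n\rangle_F\,u^0.$$
Summed over $w=w_j$, the squared norms of these four terms are at most $O(r|u|^2/A^2)$, $J(u)$, $2J(u)$ and $|u|^2/A$, respectively.

By (3.5), the map $\beta\mapsto\gamma^{-1/2}B(n,\beta)$ is an isometry. Using (4.3) and $|n|_F=1$, we get
$$|\Pi''B(u,w)|^2\le\frac2\gamma|\zeta(w)|^2+\frac1{4h^3\gamma}\Big(-p(u,w)^2+2|\langle u,w\rangle_F|\,|u||w|\Big).$$
The expression in parentheses is nonnegative, and $4h^3\gamma\ge42$. Finally, $\sum_j|\langle u,w_j\rangle_F||w_j|\lesssim A^{-1/2}|u|$ by Cauchy–Schwarz. Summing over $j$ proves the lemma. ∎

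### 4.4. Proof of Proposition 4.1

**Step 1: choosing a center.** Apply Lemma 2.3 to the image of $E$ in $(V/V_0,|\cdot|_F)$, and apply Lemma 2.4 to the resulting subset. We obtain a measure $\nu_0$ of entropy at least $\log|E|-8A$ and covariance at most $A^{-1}I$. Its mean $m_0$ satisfies $|m_0|^2\le2$ and
$$A/6r\le|m_0|_F^2\le0.35,$$
the upper bound coming from Lemma 4.3. Let $\Pi$ and $J$ be associated to $m_0$ as in §4.3.

**Step 2: moving the mean.** We have $\mathbb E_{\nu_0}J(f-m_0)\le(\operatorname{tr}J)/A$. So the set
$$E'=\{f\in E:J(f-m_0)\le2(\operatorname{tr}J)/A\}$$
has $\nu_0$-measure at least $\frac12$. By (2.1), $|E'|\ge e^{-18A}|E|$.

Each $f\in E'$ satisfies $|f-m_0|_F\ge1-\sqrt{0.35}\ge\frac25$. Apply Lemma 2.3 to the vectors $(f-m_0)/|f-m_0|_F$ in $V/V_0$, and then apply Lemma 2.4 to the resulting subset of $E'$. This gives a measure $\nu$ with $\operatorname{Ent}(\nu)\ge\log|E|-26A$.

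Let $m$ be the mean of $\nu$, and put $u=m-m_0$. By construction and the convexity of $J$,
$$|u|^2\ge\frac A{40r},\qquad J(u)\lesssim\frac{r^{3/2}}{A^2}.\tag{4.4}$$

**Step 3: comparing the two bounds.** Define $x$, $\varphi_j$, $w_j$ and $P$ from $\nu$ as in §4.2. Since $f-m_0=u+x$, equation (4.2) says that $\Pi^\perp B(x,x)+2\Pi^\perp B(u,x)$ is constant. Multiplying by $\varphi_j$ and averaging gives
$$2\Pi^\perp B(u,w_j)=-\Pi^\perp B(M_j),\qquad M_j=\mathbb E\,\varphi_j\,x\otimes x.$$
By Lemma 2.4, the linear map $\varphi_j\mapsto M_j$ has operator norm at most $2/A$. Apply Lemma 4.2 to the projection onto the span of the $B(M_j)$. We obtain
$$\sum_j|\Pi^\perp B(u,w_j)|^2\lesssim r^{3/2}/A^2.\tag{4.5}$$

In the other direction, (P3) gives
$$\sum_j|B(u,w_j)|^2=\tfrac12p(u)\cdot P+\tfrac{h+1}{2h}\sum_jp(u,w_j)^2.$$
Since $\frac12-0.65(\frac23+\frac1{42})\ge\frac1{20}$, Lemmas 4.3 and 4.4 imply
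$$\sum_j|\Pi^\perp B(u,w_j)|^2\ge\tfrac1{20}\,p(u)\cdot P-O\Big(J(u)+\big(rA^{-2}+A^{-1/2}\big)|u|^2\Big).$$
By Lemma 2.1(2) and Lemma 4.3,
$$p(u)\cdot P\ge\frac{|u|^2P^2}{2P\cdot\Omega}\ge\frac{\eta|u|^2}{48}.$$

For $r_0$ large, this main term absorbs the error terms involving $|u|^2$. Combining with (4.4) and (4.5), we get $\eta A/r\lesssim r^{3/2}/A^2$. Equivalently, $\eta c_1^3\lesssim1$, which is false for large $c_1$. ∎

## 5. Maps to a Kodaira fibration

We now combine the scales to prove the following.

**Theorem 5.1.** *There is an absolute constant $C$ such that, for $\mathcal Y\to T$ and $S\to T$ as in Section 3, the number of surjective $T$-morphisms $S\to\mathcal Y$ is at most $\exp(C(g/h)^{5/6}\log(2g/h))$.*

We have no a priori bound on $\delta/\delta_0$, so we cannot simply iterate Proposition 4.1. Instead we attach a dimension to each ball and induct on that dimension.

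### 5.1. The dimension of a ball

For $f\in\operatorname{Hol}_d$ and $t>0$, let $k(f,t)$ be the largest dimension of a subspace of $V$ on which
$$p(v)\cdot p(f)\le t|v|_F^2.$$
Such a subspace meets $V_0$ trivially, so $k(f,t)\le g/h$. The function $k(f,t)$ is nondecreasing in $t$. It is at least $1$ for $t\ge\delta_0$, as the line through $f$ shows. By Lemma 2.1(3),
$$k(f,t)\le k\big(f',2t+2\delta(f,f')\big).\tag{5.1}$$

**Lemma 5.2.** *For $u,v\in V$,*
$$p(u)\cdot p(v)\le9\max\big(p(u)^2,\ p(v)^2,\ p(u-v)^2\big).$$

*Proof.* Let $\mu$ be the maximum. Each of $B(u,u)$, $B(v,v)$ and $B(u-v,u-v)$ has squared norm at most $\frac76\mu$. By polarization, $|B(u,v)|^2\le\frac94\cdot\frac76\mu$. Now (P3) gives
$$\gamma\,p(u)\cdot p(v)=|B(u,v)|^2-\tfrac{h+1}{2h}\langle B(u,u),B(v,v)\rangle\le\big(\tfrac94+\tfrac23\big)\tfrac76\mu.$$
The claim follows since $\gamma\ge\frac7{18}$. ∎

**Lemma 5.3.** *Put $K=10^4$. If $\delta=\delta(f,f')\ge Kt$, then*
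$$k(f,t)+k(f',t)\le k(f,K\delta).$$

*Proof.* Let $U$ and $U'$ be subspaces realizing $k(f,t)$ and $k(f',t)$. For $u\in U$ and $v\in U'$, Lemma 2.1(3) gives
$$p(u+v)\cdot p(f)\le2t|u|_F^2+4(t+\delta)|v|_F^2.\tag{5.2}$$

Suppose that $|u|_F=|v|_F=1$. Further applications of Lemma 2.1(3) give
$$p(u)^2\le4t,\qquad p(v)^2\le4t,\qquad \delta\le6t+4p(u)\cdot p(v).$$
Thus $p(u)\cdot p(v)\ge\delta/5$. Since $4t<\delta/45$, Lemma 5.2 forces $p(u-v)^2\ge\delta/45$. On the other hand, Lemma 2.1(3) and (5.2) give
$$p(u-v)^2\le4\big(p(u-v)\cdot p(f)\big)|u-v|_F^2\le20\delta|u-v|_F^2.$$
Hence $\langle u,v\rangle_F\le1-\frac1{1800}$.

It follows that $|u+v|_F^2\ge\frac1{1800}(|u|_F^2+|v|_F^2)$ for all $u\in U$ and $v\in U'$. So the sum $U+U'$ is direct. By (5.2), every $w\in U\oplus U'$ satisfies $p(w)\cdot p(f)\le9000\,\delta|w|_F^2$. ∎

### 5.2. Proof of Theorem 5.1

Apply Proposition 4.1 with $\eta=1/(20K^2)$ and $r=\lceil\max(g/h,r_0)\rceil$. For an integer $k\ge0$, let $n(k)$ be the largest cardinality of a ball $D(f,s)$ with $k(f,10Ks)\le k$. Then $n(0)=0$ and $n(r)=|\operatorname{Hol}_d|$. We claim that
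$$n(k)\le42r\exp(cr^{5/6})\max\big(1,n(\lfloor k/2\rfloor)\big).\tag{5.3}$$

Let $D=D(f,s)$ be a nonempty ball with $k(f,10Ks)\le k$. For $j\ge0$, put $s_j=2^j\delta_0$ and $t_j=s_j/K$. Call $f'\in D$ *$j$-heavy* if $k(f',t_j)>k/2$.

If $f',f''\in D$ and $\delta(f',f'')\ge s_j$, then Lemma 5.3 and (5.1) give
$$k(f',t_j)+k(f'',t_j)\le k(f',4Ks)\le k(f,10Ks)\le k.$$
So $f'$ and $f''$ are not both $j$-heavy.

Choose $f_1\in D$ that is $j$-heavy for the least possible $j$. If no point is heavy for any $j$, choose $f_1$ arbitrarily. Partition $D$ into the shells
$$E_j=\{f'\in D:s_j\le\delta(f_1,f')<2s_j\}.$$

**The size of a shell.** No $f'\in E_j$ is $j$-heavy, because $f_1$ would then be $j$-heavy as well. Therefore $|D(f',t_j/10K)|\le n(\lfloor k/2\rfloor)$ for each $f'\in E_j$. Since $t_j/10K=2\eta s_j$, Proposition 4.1 applied to $E_j\subset D(f_1,2s_j)$ gives
$$|E_j|\le\exp(cr^{5/6})\max\big(1,n(\lfloor k/2\rfloor)\big).$$

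**The number of shells.** Suppose that $E_j\ne\emptyset$ and $j\ge14$, so that $t_j\ge\delta_0$. By Lemma 5.3,
$$k(f_1,t_j)+1\le k(f_1,2Ks_j)\le k(f_1,t_{j+28}).$$
This can happen for at most $28r$ values of $j$. So at most $14+28r\le42r$ shells are nonempty, which proves (5.3).

Iterating (5.3) gives
$$|\operatorname{Hol}_d|\le\big(42r\exp(cr^{5/6})\big)^{1+\log_2r}.$$
By Riemann–Hurwitz, $d\le(g-1)/(h-1)\le2g/h$. Summing over $d$ completes the proof. ∎

## 6. Maps to a very general Riemann surface

**Theorem 6.1.** *Let $C$ be the constant of Theorem 5.1, and let $g\ge h\ge3$. There is a proper closed subvariety $Z_g\subset\mathcal M_h$ such that, for every $Y\notin Z_g$ and every compact Riemann surface $X$ of genus $g$,*
$$|\operatorname{Hol}(X,Y)|\le\exp\big(C(g/h)^{5/6}\log(2g/h)\big).$$
*In particular, for very general $Y$ the bound holds for all $g\ge h$ and all $X$.*

*Proof.* Let $\ell$ be the least integer exceeding the stated bound. We use the fine moduli spaces $\mathcal M_g[3]$ and $\mathcal M_h[3]$ of curves with level-three structure. Maps $X\to Y$ have bounded degree. Hence the tuples $(X,Y,f_1,\dots,f_\ell)$, with the $f_i$ distinct and nonconstant, are parametrized by a scheme $\mathcal P$ of finite type over $\mathcal M_g[3]\times\mathcal M_h[3]$.

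The image of $\mathcal P$ in $\mathcal M_h[3]$ is constructible, so it suffices to show that it contains no nonempty Zariski open set. Suppose that it contains such a set $U$.

Since $h\ge3$, the boundary of the Satake compactification of $\mathcal M_h[3]$ has codimension at least two. A general complete intersection curve $T_0$ in that compactification is therefore a smooth projective curve contained in $\mathcal M_h[3]$, and it meets $U$. By the Lefschetz theorem for smooth quasiprojective varieties [GM, Part II, §1.2], the map $\pi_1(T_0)\to\pi_1(\mathcal M_h[3])$ is surjective. So the monodromy over $T_0$ has finite index in $\operatorname{Sp}_{2h}(\mathbb Z)$.

Choose an irreducible curve in $\mathcal P$ that dominates $T_0$, and let $T$ be its smooth projective model. The universal curve pulls back along $T\to T_0$ to a smooth family $\mathcal Y\to T$ with Zariski dense monodromy. Over an open subset of $T$ we also have a family of genus $g$ curves with $\ell$ distinct fiberwise nonconstant maps to $\mathcal Y$.

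Complete this second family to a smooth projective surface $S\to T$, and blow up until all $\ell$ maps are morphisms. This contradicts Theorem 5.1. ∎

**Corollary 6.2.** *Let $Y$ be very general of genus $h\ge3$, and let $X$ have genus $g\ge h$. The number of nonconstant holomorphic maps $\operatorname{PConf}_n(X)\to\operatorname{PConf}_m(Y)$ is at most*
$$n^m\exp\big(Cm(g/h)^{5/6}\log(2g/h)\big).$$

*Proof.* By [CS, Theorem 6.1], such a map is either forgetful up to isomorphisms and permutations, or the composition of a coordinate projection with a map $X\to\operatorname{PConf}_m(Y)$. In the second case some coordinate $X\to Y$ is surjective, so no coordinate is constant. In both cases, each of the $m$ coordinates has the form $f(x_j)$ with $f\in\operatorname{Hol}(X,Y)$ and $1\le j\le n$. Now apply Theorem 6.1. ∎
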